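\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\II}{\mathbb I}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\bu}{\bar u}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Systems of singular stochastic PDEs\\ reflected in a smooth domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
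\maketitle

\begin{abstract}
We study systems of singular stochastic heat equations whose solutions are
kept in a bounded smooth domain by normal or oblique reflection. In the full
subcritical regime, we prove local existence and an a priori estimate for
every model, and global existence for normal reflection in a convex domain.
For a class of Gaussian noises which includes space-time white noise in
dimension one and spatial white noise in dimensions two and three, the
solution is almost surely unique if the noise is nowhere tangent to the
boundary. It is then the limit of the renormalised approximations, with the
counterterms of the equation without reflection.
\end{abstract}

\medskip
{\it Keywords:} singular SPDE, regularity structures, oblique reflection,
Skorohod problem, contact set, path-by-path uniqueness

{\it MSC2020 subject classifications:} 60H17, 60L30, 60H15, 35K86

\section{Introduction}

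Stochastic heat equations with reflection go back to Nualart and Pardoux
\cite{np} and Donati-Martin and Pardoux \cite{dmp}; see \cite{zambotti} for
an account. Vector-valued solutions confined to a convex set were studied in
\cite{bounebache,zhang}. In these works the space dimension is one, and the
noise is additive or is treated by It\^o's calculus. Singular equations such
as the generalised parabolic Anderson model are outside this framework. They
are solved, after renormalisation, by the theory of regularity structures
\cite{hairer}. In this paper we solve singular systems with reflection,
\begin{align}
(\partial_t-\Delta)u=g_0(u)+\sum_{i=1}^m g_i(u)\xi_i+v(u)\eta,\qquad
u(t,x)\in\bar D,\quad x\in\TT^d.\label{eq}
\end{align}
Here $D\subset\RR^n$ is a bounded smooth domain, $v$ points into $D$, and
$\eta$ is a nonnegative measure carried by the set $\{u\in\partial D\}$. The
noises have parabolic regularity $\alpha-2$, where $\alpha\in(0,1)$ is
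arbitrary. Since $\eta$ is only a measure, the fixed point argument of
\cite{hairer} does not apply, and for $n\ge2$ there is no comparison principle
to replace it. We know of no published existence or uniqueness theorem for
such systems. Obstacle problems for scalar equations with noise which is rough
in time only are treated in \cite{lzz}.

Our starting point is Aida's work \cite{aida} on rough differential equations
with path-dependent bounded variation terms. He keeps the reflection term as a
separate unknown, bounds its total variation by the oscillation of the path,
and pairs it with the noise in Young's sense, so that no new iterated integral
is needed. Compactness then gives existence, and also continuity at every
driver for which the solution is unique. We carry this plan over to
(\ref{eq}), with the heat potential of $\eta$ in the role of the total
variation. Uniqueness needs a further argument.

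The paper is arranged in the following way. In Section 2, we define solutions
by comparing them, on short time intervals, with the flow of the equation
without reflection. We then state the main theorem (Theorem~\ref{main}).

In Section 3, we prove existence and the a priori estimate by a projection
scheme. For convex domains we obtain global solutions from a parabolic form of
Tanaka's inequalities \cite{tanaka}.

In Section 4, we prove uniqueness. For reflected rough differential equations,
uniqueness holds in dimension one \cite{dght} and fails in dimension two
\cite{gassiat}. Gassiat suggested in \cite{gassiat} that non-degeneracy of the
noise may restore it, and we prove a statement of this kind for (\ref{eq}). We
first show that the contact set of every solution is thin. On a thin set, the
difference of two reflection measures can be paired with H\"older functions,
with a bound which is linear in the difference of the solutions. Restricting a
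rough coefficient to boundary times in order to gain regularity is close in
spirit to \cite{bl}. The contact set of the scalar equation with additive
white noise was studied by other methods in \cite{dmz}.

In Section 5, we deduce that the solution mapping is continuous. In Section 6,
we verify our assumption for Gaussian noises and prove the convergence of the
renormalised approximations (Corollary~\ref{cor}). Section 7 is an appendix on
the flow without reflection. It is the only place where modelled distributions
are used.

\section{Preliminaries and Main Theorem}

Let $\TT^d=\RR^d/\mathbb Z^d$ and $\cL=\partial_t-\Delta$. We write $z=(t,x)$,
$z'=(a,y)$ and $|z|=\sqrt{|t|}+|x|$. Balls and H\"older seminorms
$[\,\cdot\,]_\beta$ refer to this metric. The supremum norm is $\|\cdot\|$,
and $u_t=u(t,\cdot)$. Let $p_t$ be the heat kernel, $P_t$ the heat semigroup
and $G(t,x)=p_t(x)1_{t>0}$. We put
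\[
\rho_r(x)=r^{-d}e^{-|x|/r},\qquad \rho(t,x)=\rho_{\sqrt t}(x).
\]
For $0<r\le R\le1$ we have the elementary bounds
\begin{align}
\begin{gathered}
p_{r^2}\le C\rho_r,\qquad \rho_r\le(R/r)^d\rho_R,\qquad
\rho_R*\rho_{r/2}\le C\rho_R,\\
C^{-1}\rho_R\le\rho_R*p_{r^2}\le C\rho_R,\qquad
\rho_R*|\nabla p_{r^2}|\le Cr^{-1}\rho_R.
\end{gathered}\label{rho}
\end{align}
Throughout, $0<\theta<\alpha<1$ and $\alpha$ is irrational. The symbol $\II$
denotes either $[0,T]$, in which case $\ep=0$, or a grid
$[0,T]\cap\ep\mathbb Z$.

\begin{lem}\label{holder}
Let $0<\beta<1$. Let $w=1$, or $w=\rho_R(x_0-\cdot)$ with $T\le R^2\le1$.
Suppose that $F:\II\to C(\TT^d)$ satisfies $F_0=0$ and
$|F_t-P_{t-s}F_s|\le(t-s)^{\beta/2}w$ for $s<t$. Then
\[
|F(z)-F(z')|\le C(|z-z'|+\sqrt\ep)^\beta\,(w(x)+w(y)).
\]
\end{lem}

\begin{proof}
First let $a=t$. If $|x-y|^2+\ep\ge t/4$, use $|F_t|\le t^{\beta/2}w$.
Otherwise take $r$ comparable to $|x-y|+\sqrt\ep$ with $r^2\in\II$, $r^2\le t$,
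and let $\tau_j=\min(4^jr^2,t)$. Then
\[
P_{r^2}F_{t-r^2}=\sum_{j:\,\tau_j<t}P_{\tau_j}
\bigl(F_{t-\tau_j}-P_{\tau_{j+1}-\tau_j}F_{t-\tau_{j+1}}\bigr).
\]
By (\ref{rho}) the gradient of this function is at most $Cr^{\beta-1}w$. It
differs from $F_t$ by at most $r^\beta w$. This proves the case $a=t$. Applying
that case to $P_{t-s}F_s-F_s$ gives the estimate in time.
\end{proof}

We write $\int_{(s,t)}$ for the integral over $(s,t)\times\TT^d$. For a measure
$\mu$, and for a nonnegative measure $\eta$ on $\II\times\TT^d$, we set
\[
\Psi_{s,t}(\mu)=\int_{(s,t]}P_{t-a}\,\mu(da),\qquad
A(\eta)=\sup_{s<t\text{ in }\II}
\frac{\|\Psi_{s,t}(\eta)\|}{(t-s)^{\theta/2}}.
\]
The next lemma takes the place of the Young estimate in \cite{aida}.

\begin{lem}\label{potential}
Let $\eta\ge0$, and let $s<t$ be points of $\II$ with $t-s\le1$. Then
\begin{align}
\int_{(s,t)}(t-a)^{\theta/2}\rho(z-z')\,\eta(dz')
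&\le C(t-s)^{\theta/2}\|\Psi_{s,t}(\eta)\|,\label{pot1}\\
\int_{(s,t)}\rho(z-z')\,\eta(dz')&\le CA(\eta)(t-s)^{\theta/2}.\label{pot2}
\end{align}
If $\ep=0$, every ball of radius $r\le1$ has mass at most
$CA(\eta)r^{d+\theta}$.
\end{lem}

\begin{proof}
For $0\le t-a\le r^2$ we have $\rho_r\le C\rho_r*p_{t-a}$. Since $\eta\ge0$,
\[
\int_{(t-r^2,t]}\rho_r(x-y)\,\eta(dz')
\le C\rho_r*\Psi_{t-r^2,t}(\eta)(x)\le C\|\Psi_{t-r^2,t}(\eta)\|.
\]
This gives the last assertion. On the layer $r^2/4\le t-a<r^2$ we have
$\rho(z-z')\le2^d\rho_r(x-y)$. Summing over $r=2^{-j}\sqrt{t-s}$ gives
(\ref{pot1}) and (\ref{pot2}). On a grid only layers with $r^2>\ep$ occur, and
$t-r^2$ can be rounded down to a grid point.
\end{proof}

We now describe the equation. Let $\phi,v,g_0,\dots,g_m$ be smooth functions on
$\RR^n$, bounded together with all derivatives. We assume that $D=\{\phi>0\}$
is bounded, that $\partial D=\{\phi=0\}$, and that
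\[
|\nabla\phi|=1,\qquad\nabla\phi\cdot v=1\qquad\text{on }\partial D.
\]
Normal reflection is the case $v=\nabla\phi$ on $\partial D$.

We use the regularity structure of \cite{hairer} for (\ref{eq}) without the
term $v(u)\eta$, with noise symbols $\Xi_1,\dots,\Xi_m$ of degree $\alpha-2$.
Let $Z$ be an admissible model which is periodic in space, and let $\xi_i$ be
the distribution it assigns to $\Xi_i$. We denote by $S_{s,t}u$ the value at
time $t$ of the solution without reflection which starts at time $s$ from
$u\in C(\TT^d,\RR^n)$. All times lie in a fixed bounded interval. Unless stated
otherwise, constants depend only on $d,\theta,\alpha,\phi,v,g$ and a bound for
the norm of $Z$ on a neighbourhood of this interval. The following proposition
is proved in Section 7.

\begin{pro}\label{flow}
Let $b>0$. There are $\tau,C>0$ such that the following hold whenever
$0<t-s=r^2\le\tau$ and $u,\bu,u+h,\bu+h$ and the constant $c$ have norm at most
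$b$.
\begin{enumerate}
\item[$(1)$] $S_{s,t}u$ is defined, continuous in $t$, of class $C^1$ in $u$
and locally Lipschitz in $Z$. Moreover $S_{a,t}S_{s,a}=S_{s,t}$ and
$\|S_{s,t}u-P_{t-s}u\|\le Cr^\theta$.
\item[$(2)$] $|S_{s,t}u-S_{s,t}\bu-P_{t-s}(u-\bu)|\le
Cr^\theta\rho_r*|u-\bu|$.
\item[$(3)$] $|S_{s,t}(u+h)-S_{s,t}u-S_{s,t}(\bu+h)+S_{s,t}\bu|\le
Cr^\theta\|u-\bu\|\,\rho_r*|h|$.
\item[$(4)$] $\|S_{s,t}c-c-\sum_{i=1}^mg_i(c)\,
G*(1_{(s,\infty)}\xi_i)(t)\|\le Cr^{2\theta}$.
\end{enumerate}
\end{pro}

We fix $b=2+\sup_{c\in D}|c|$ and the corresponding $\tau$, which we take
small.

\begin{defin}\label{solution}
Let $u_0\in C^\theta(\TT^d,\bar D)$. A pair $(u,\eta)$ is a solution of
(\ref{eq}) on $[0,T]$ if the following hold.
\begin{itemize}
\item[(i)] $u\in C^\theta([0,T]\times\TT^d,\bar D)$ has initial value $u_0$.
\item[(ii)] $\eta$ is a nonnegative measure on $(0,T]\times\TT^d$ with
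$A(\eta)<\infty$ and $\int\phi(u)\,d\eta=0$.
\item[(iii)] For some $C'$, all sufficiently small $t-s>0$ and all $x$,
\begin{align}
\bigl|u_t-S_{s,t}u_s-\Psi_{s,t}(v(u)\eta)\bigr|(x)\le
C'\int_{(s,t)}(t-a)^{\theta/2}\rho(z-z')\,\eta(dz').\label{davie}
\end{align}
\end{itemize}
\end{defin}

For uniqueness we need a condition on the coefficients and one on the noise.
Let $0<H\le1$ and $\ep_0=H/(20d+44)$. For $r=2^{-k}$, let $M=M(r)$ be the power
of two in $[r^{-\ep_0},2r^{-\ep_0})$. An {\it $r$-box} is a closed cell of the
lattice $r^2\mathbb Z\times r\mathbb Z^d$.

\begin{assumption}\label{ass}
We have $H/(1+\ep_0)<\theta<\alpha<H$, and the following hold.
\begin{itemize}
\item[(N)] $\sum_{i=1}^m(\nabla\phi\cdot g_i)^2>0$ on $\partial D$.
\item[(S)] For each $T$ there is $X\in C^\theta([0,T]\times\TT^d,\RR^m)$, with
$\cL X_i-\xi_i$ bounded, such that the following is true for all small dyadic
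$r$. Let $Q\subset[0,T]\times\TT^d$ be an $Mr$-box and let
$f(z)=\ell\cdot X(z)+p\cdot x$ on $Q$, where $|\ell|=1$ and $|p|\le1/r$. Then
$\{f\le\min_Qf+r^H\}$ meets at most $M^{d+H/2}$ of the $r$-boxes contained in
$Q$.
\end{itemize}
\end{assumption}

\begin{thm}\label{main}
Let $Z$ be an admissible model and $u_0\in C^\theta(\TT^d,\bar D)$.
\begin{enumerate}
\item[$(1)$] There is a solution on some interval $[0,T_0]$, where $T_0$
depends on $u_0$ only through a bound for $[u_0]_\theta$. Every solution on
$[0,T]$ with $T\le T_0$ satisfies
\begin{align}
A(\eta)+[u-P_\cdot u_0]_\theta\le C_*,\label{apriori}
\end{align}
where $C_*$ does not depend on $u_0$.
\item[$(2)$] If $D$ is convex and the reflection is normal, every solution
extends to all positive times.
\item[$(3)$] Under Assumption~$\ref{ass}$, there is at most one solution on any
interval $[0,T]$.
\end{enumerate}
\end{thm}

\begin{rem}
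(1) Condition (iii) is a local expansion in the manner of Davie \cite{davie}.
For smooth noise it is equivalent to the usual weak formulation; see
Proposition~\ref{smooth}.

\noindent
(2) Condition (S) says that the near-minima of the linear solution are sparse.
It involves neither $D$, $v$, $g$ nor the higher components of the model. It
holds almost surely for the Gaussian noises of Section 6.

\noindent
(3) When the noise and the solution do not depend on $x$, (\ref{eq}) is a
reflected rough differential equation. In view of \cite{gassiat}, one cannot
expect uniqueness for systems without a hypothesis such as
Assumption~\ref{ass}.

\noindent
(4) Outside the case (2), we obtain a solution only up to a time at which
$[u_t]_\theta$ blows up. We do not treat domains with corners.
\end{rem}

\section{Proof of Theorem~\ref{main} (1) and (2)}

Choose $\chi\in C_c^\infty((1/4,4))$ with $\sum_R\chi(a/R^2)=1$ for $a>0$, the
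sum being over dyadic $R$. For fixed $z$, let $\chi_R(z')=\chi((t-a)/R^2)$. We
say that $\psi$ is {\it of class $(R,z)$} if it vanishes unless
$R^2/4\le t-a\le4R^2$ and, with $w(z')=\rho_{4R}(x-y)$,
\begin{align}
|\psi(z')|\le CR^\theta w(z'),\qquad
|\psi(z')-\psi(z'')|\le C|z'-z''|^\theta(w(z')+w(z'')).\label{class}
\end{align}
If $f$ is bounded and $\theta$-H\"older, then multiplication by $f$ preserves
the class, and $\chi_RG(z-\cdot)(f-f(z))$ belongs to it. Functions on
$[0,T]\times\TT^d$ are extended constantly in time when necessary.

\begin{lem}\label{kernel}
Let $u,\bu$ be $\theta$-H\"older functions with values in $\bar D$. There is a
continuous matrix-valued function $K^u_z$ on $[t-\tau,t)\times\TT^d$ such that
the derivative of the flow is
$(S'_{a,t}(u_a)h)(x)=\int K^u_z(a,y)h(y)\,dy$. It satisfies
\begin{align}
\begin{aligned}
|K^u_z(z')-G(z-z')I|&\le C(t-a)^{\theta/2}\rho(z-z'),\\
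|K^u_z(z')-K^{\bu}_z(z')|&\le C\|u_a-\bu_a\|\,\rho(z-z').
\end{aligned}\label{K}
\end{align}
For $4R^2\le\tau$, the function $\chi_R(K^u_z-G(z-\cdot)I)$ is of class
$(R,z)$, with a constant which also depends on $[u]_\theta$.
\end{lem}

\begin{proof}
Proposition~\ref{flow} (2) and (3) give a bounded kernel which satisfies
(\ref{K}) for almost every $y$. Let $a<a'<t$ and $J=K^u_z-G(z-\cdot)I$. We have
$S'_{a,t}(u_a)=S'_{a',t}(S_{a,a'}u_a)S'_{a,a'}(u_a)$ and
$\|S_{a,a'}u_a-u_{a'}\|\le C(a'-a)^{\theta/2}$. Using
Proposition~\ref{flow} (3) for the first factor and (2) for the second, we get
\[
|J_a-P_{a'-a}J_{a'}|\le C(a'-a)^{\theta/2}\,
(\rho_{\sqrt{t-a'}}*\rho_{\sqrt{a'-a}})(x-\cdot).
\]
Letting $a'\downarrow a$ shows that $J_a$ has a continuous version. When $t-a$
and $t-a'$ lie in $[R^2/4,4R^2]$, the right side is at most
$C(a'-a)^{\theta/2}\rho_{4R}(x-\cdot)$. The same bound holds for $\chi_RJ$,
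because $|J|\le CR^\theta\rho_{4R}(x-\cdot)$ there. Lemma~\ref{holder}, with
time reversed, gives (\ref{class}) and hence joint continuity.
\end{proof}

Next we prove a version of Alekseev's nonlinear variation of constants formula
\cite{alekseev}.

\begin{lem}\label{voc}
Every solution satisfies, for $0<t-s\le\tau$,
\begin{align}
u(z)=S_{s,t}u_s(x)+\int_{(s,t)}K^u_z(z')v(u(z'))\,\eta(dz').\label{alek}
\end{align}
In particular $(\ref{davie})$ holds for $t-s\le\tau$ with a constant
independent of the solution. The concatenation of two solutions is a solution.
\end{lem}

\begin{proof}
Let $t'<t$, let $\{t_k\}$ be a partition of $[s,t']$, and put
$h_k=u_{t_k}-S_{t_{k-1},t_k}u_{t_{k-1}}$. As the mesh tends to zero,
$\max_k\|h_k\|\to0$. By (\ref{davie}), $\sum_k\|h_k\|_{L^1}$ stays bounded and
$\sum_k\delta_{t_k}\otimes h_k\,dy$ converges weakly to $v(u)\eta$ on $[s,t']$.
We have
\[
S_{t',t}u_{t'}-S_{s,t}u_s=\sum_k
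\bigl\{S_{t_k,t}u_{t_k}-S_{t_k,t}(u_{t_k}-h_k)\bigr\}.
\]
By Proposition~\ref{flow} (3), the $k$-th term differs from
$S'_{t_k,t}(u_{t_k})h_k$ by at most $C(t-t')^{-d/2}\|h_k\|\|h_k\|_{L^1}$. Since
$K^u_z$ is continuous, the sum at $x$ converges to the integral over $(s,t')$.
Let $t'\uparrow t$ and use (\ref{pot2}) to obtain (\ref{alek}). Now (\ref{K})
gives (\ref{davie}). We used (\ref{davie}) only for consecutive partition
points, so the proof also applies to a concatenation.
\end{proof}

We construct solutions by a projection scheme. The map
$(c,\lambda)\mapsto c-\lambda v(c)$ is a diffeomorphism from
$\partial D\times(-\lambda_0,\lambda_0)$ onto a neighbourhood of $\partial D$,
for some $\lambda_0>0$. Hence there are continuous maps $\pi$ and $\lambda$,
defined near $\bar D$, such that
\begin{gather*}
\pi(c)=c+\lambda(c)v(\pi(c))\in\bar D,\qquad\lambda(c)\,\phi(\pi(c))=0,\\
0\le\lambda(c)\le C\operatorname{dist}(c,D).
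\end{gather*}
With $t_k=k\ep$ we define, as long as this is possible,
\begin{gather*}
u_{t_k}=\pi(S_{t_{k-1},t_k}u_{t_{k-1}}),\qquad
\lambda_k=\lambda(S_{t_{k-1},t_k}u_{t_{k-1}}),\\
\eta=\sum_k\delta_{t_k}\otimes\lambda_k\,dy.
\end{gather*}
The telescoping sum in the last proof and Proposition~\ref{flow} (2) show that
the scheme satisfies (\ref{davie}) at grid points with $t-s\le\tau$, uniformly
in $\ep$. By (\ref{pot1}), both solutions and the scheme therefore satisfy
\begin{align}
\|u_t-P_{t-s}u_s-\Psi_{s,t}(v(u)\eta)\|\le
C(t-s)^{\theta/2}\bigl(1+\|\Psi_{s,t}(\eta)\|\bigr).\label{linear}
\end{align}

\begin{lem}\label{bootstrap}
Let $(u,\eta)$ be a solution or the scheme on $\II$, with $T\le\tau$. Put
$A=A(\eta)$ and $N=\sup|u(z)-u(z')|/(|z-z'|+\sqrt\ep)^\theta$. Then
\begin{align}
N&\le N(A):=C(1+A+[u_0]_\theta),\label{N}\\
A&\le C_1+C_1(1+N)(A+N)T^{\theta/2}.\label{A}
\end{align}
The same holds on every subinterval.
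\end{lem}

\begin{proof}
By (\ref{linear}), $\|u_t-P_{t-s}u_s\|\le C(1+A)(t-s)^{\theta/2}$. Applying
Lemma~\ref{holder} to $u-P_\cdot u_0$ gives (\ref{N}).

Let $u(z)\in\partial D$, $s<t$, $r=\sqrt{t-s}$ and $\nu=\nabla\phi(u(z))$. We
take the scalar product of the expression in (\ref{linear}) with $\nu$. Since
$\nu\cdot v(u(z))=1$,
\begin{align}
\Psi_{s,t}(\eta)(x)\le{}&Cr^\theta\bigl(1+\|\Psi_{s,t}(\eta)\|\bigr)
+\nu\cdot\bigl(u(z)-P_{t-s}u_s(x)\bigr)\nonumber\\
&+C\int_{(s,t)}G(z-z')|u(z)-u(z')|\,\eta(dz').\label{contact}
\end{align}
From $\phi(u_s(y))\ge0=\phi(u(z))$ we get
$\nu\cdot(u(z)-u_s(y))\le C|u(z)-u_s(y)|^2$. So the second term is at most
$CN^2r^{2\theta}$. In the third term,
$G(z-z')|u(z)-u(z')|\le CNr^\theta\rho(z-z')$, so by (\ref{pot2}) this term is
at most $CNAr^{2\theta}$.

It remains to pass from contact points to all points. For a solution,
$\Psi_{s,\cdot}(\eta)$ is continuous by Lemma~\ref{holder}, vanishes at time
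$s$, and solves the heat equation off $\supp\eta$. For the scheme,
$\Psi_{s,t_k}(\eta)=P_\ep\Psi_{s,t_{k-1}}(\eta)$ wherever $\lambda_k=0$. In both
cases the maximum principle gives (\ref{A}).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$ $(1)$]
Let $A_1=C_1+1$. Suppose that the scheme is defined up to $t_{k-1}$, with
$A\le A_1$. Then
$\|S_{t_{k-1},t_k}u_{t_{k-1}}-u_{t_{k-1}}\|\le CN(A_1)\ep^{\theta/2}$. For small
$\ep$ the next step is therefore defined, and
$\|\lambda_k\|\le C_2N(A_1)\ep^{\theta/2}$. Hence
$A\le A_2:=2A_1+C_2N(A_1)$ up to time $t_k$. Choose $T_0\le\tau$ such that
\[
C_1(1+N(A_2))(A_2+N(A_2))T_0^{\theta/2}\le1.
\]
If $t_k\le T_0$, then (\ref{A}) improves the bound to $A\le A_1$. By induction,
the scheme is defined on $[0,T_0]$, with $A\le A_1$ and $N\le N(A_1)$.

Let $\ep=2^{-k}T_0$. Along a subsequence, the schemes converge uniformly on
their grids to some $u\in C^\theta$, and their measures converge weakly to some
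$\eta$. The mass of a strip $(s,t]\times\TT^d$ with grid endpoints is at most
$A_1(t-s)^{\theta/2}$. So $\eta$ charges no time slice. Also
$\int\phi(u)\,d\eta=0$. For $s<t$ in one of the grids, we test (\ref{davie})
and the bound on $\Psi_{s,t}(\eta)$ against continuous functions of $x$ and
pass to the limit. This gives both inequalities for almost every $x$. The bound
on $\Psi_{s,t}(\eta)$ extends to all $s,t,x$ by lower semicontinuity. By
(\ref{pot2}) all terms of (\ref{davie}) are then continuous in $(s,t,x)$. Thus
$(u,\eta)$ is a solution.

Now let $(u,\eta)$ be any solution on $[0,T]$, $T\le T_0$. Its norms are
finite, so (\ref{A}) gives $A\le A_1$ on all sufficiently short intervals. Let
$t_*$ be the largest time such that $A\le A_1$ on $[0,t_*]$. If $t_*<T$, then
$A\le2A_1\le A_2$ on a slightly longer interval. By (\ref{A}), $A\le A_1$ there,
which is a contradiction. Hence $A(\eta)\le A_1$, and Lemma~\ref{holder} gives
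(\ref{apriori}).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$ $(2)$]
By (1) and concatenation, it suffices to bound $[u_t]_\theta$ on bounded time
intervals. If $Y$ is continuous and $\cL Y=\mu$ is a vector measure with
$A(|\mu|)<\infty$, then mollification shows $\cL|Y|^2\le2Y\cdot\mu$. Hence
\begin{align}
|Y_t|^2\le P_{t-s}|Y_s|^2+2\Psi_{s,t}(Y\cdot\mu).\label{tanaka}
\end{align}
Fix $s$, and put $Y_t=P_{t-s}u_s+\Psi_{s,t}(v(u)\eta)$ and $E=u-Y$. Let $D$
contain the ball with centre $c$ and radius $\delta$. By convexity,
$(u-c)\cdot v(u)\le-\delta$ on $\supp\eta$. As long as $|E|\le\delta/2$,
(\ref{tanaka}) for $Y-c$ gives
$\Psi_{s,t}(\eta)\le(\operatorname{diam}D)^2/\delta$. By (\ref{linear}) and
continuity, this remains true for $t-s\le\tau_1$, where $\tau_1$ does not
depend on the solution. On this interval $[E]_\theta\le C$ by
Lemma~\ref{holder}.

Let the superscript $e$ denote translation by $e$ in space. By convexity,
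$(u-u^e)\cdot(v(u)\eta-v(u^e)\eta^e)\le0$. So (\ref{tanaka}) for $Y-Y^e$ gives
\[
\|Y_t-Y^e_t\|^2\le\|u_s-u^e_s\|^2+C|e|^\theta.
\]
Thus $[u_t]_{\theta/2}\le[u_s]_{\theta/2}+C$, and by iteration
$[u_t]_{\theta/2}$ is bounded. Next, (\ref{tanaka}) for $Y-u_s(x)$ gives
\[
|Y_t(x)-u_s(x)|^2\le P_{t-s}\bigl(|u_s-u_s(x)|^2\bigr)(x)+C(t-s)^{\theta/2}.
\]
Hence the space-time seminorm $N'=[u]_{\theta/2}$ is bounded.

We return to (\ref{contact}). The first term is at most $Cr^\theta$, and the
second is nonpositive by convexity. The third is at most
$CN'Ar^{3\theta/2}$. On intervals of a fixed small length we obtain
$A\le C+A/2$. So $A$ is bounded there, and Lemma~\ref{holder} bounds
$[u_t]_\theta$.
\end{proof}

\section{Proof of Theorem~\ref{main} (3)}

In this section Assumption~\ref{ass} is in force. Constants may depend on the
solutions under consideration and on $X$.

\begin{lem}\label{thin}
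Let $(u,\eta)$ be a solution and $\cZ=\{\phi(u)=0\}$. There is $L$ such that,
for $0<r\le R\le1$ and every ball $B$ of radius $R$, the set $\cZ\cap B$ is
covered by at most
\begin{align}
L\,r^{-H/4}(R/r)^{d+H}\label{cover}
\end{align}
balls of radius $r$.
\end{lem}

\begin{proof}
It suffices to bound the number $\cN(r)$ of $r$-boxes which meet $\cZ\cap B$,
for dyadic $r$. Let $r$ be small. For each $Mr$-box $Q$ which meets
$\cZ\cap B$, choose $z_0=(t_0,x_0)\in Q\cap\cZ\cap B$. Let $\hat Q$ be the ball
with centre $z_0$ and radius $M^4r$. We call $Q$ {\it light} if
\[
\hat Q\subset[0,T]\times\TT^d\qquad\text{and}\qquad
\eta(\hat Q)\le(r/M)^d\,r^H/M.
\]
Our choice of exponents ensures that, as $r\to0$,
\begin{align}
(r/M)^\theta=o(r^H),\qquad(M^3r)^{2\theta}=o(r^H).\label{small}
\end{align}

{\it Step 1: in a light box, $\cZ$ meets at most $M^{d+H/2}$ $r$-boxes.}
Let $l=M^3r$, $s=t_0-l^2$ and $z\in Q$. Then $l^2/2\le t-s\le2l^2$. By
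(\ref{alek}),
\[
|u(z)-S_{s,t}u_s(x)|\le C\int_{(s,t)}\rho(z-z')\,\eta(dz').
\]
The region $t-a<(r/M)^2$ contributes $O((r/M)^\theta)$ by (\ref{pot2}). The rest
of $\hat Q$ contributes at most $Cr^H/M$. What remains contributes
$O((M/r)^de^{-M/4})$. So the integral is $o(r^H)$.

Put $c=u(z_0)$, $\nu=\nabla\phi(c)$ and $\ell_i=\nu\cdot g_i(c)$. By (N),
$|\ell|$ is bounded below. By Proposition~\ref{flow} (2) and (4),
\[
S_{s,t}u_s(x)=P_{t-s}u_s(x)+\sum_ig_i(c)
\bigl(X_i(t)-P_{t-s}X_i(s)\bigr)(x)+O(l^{2\theta}).
\]
Expanding $\phi$ at $c$, we find on $Q$ that
\[
\phi(u)=\ell\cdot X+F+o(r^H),\qquad
F_t=P_{t-s}\bigl(\nu\cdot(u_s-c)-\ell\cdot X(s)\bigr).
\]
On $Q$ we have $|\nabla F|\le Cl^{\theta-1}$ and
$|\nabla^2F|+|\partial_tF|\le Cl^{\theta-2}$. Hence $F$ differs from an affine
function of $x$, with slope $p=o(1/r)$, by at most
\[
Cl^{\theta-2}(Mr)^2\le Cr^\theta/M=o(r^H).
\]
Let $f=(\ell\cdot X+p\cdot x)/|\ell|$. Since $\phi(u)\ge0$ on $Q$ and
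$\phi(u)=0$ on $\cZ$, we obtain $f\le\min_Qf+r^H$ on $\cZ\cap Q$. The claim
follows from (S).

{\it Step 2: counting.}
If $M^4r\ge R$, then $\cN(r)\le CM^{4(d+2)}\le r^{-H/4}$. Let $M^4r<R$. The
boxes $Q$ for which $\hat Q$ leaves $[0,T]\times\TT^d$ contain at most
$CM^8(R/r)^d$ $r$-boxes in total. The balls $\hat Q$ lie in $2B$ and overlap at
most $CM^{3(d+2)}$ times, and $\eta(2B)\le CR^{d+\theta}$ by
Lemma~\ref{potential}. So the number of other boxes which are not light is at
most
\[
CM^{3(d+2)}R^{d+\theta}M^{d+1}r^{-d-H}.
\]
Each contains $M^{d+2}$ $r$-boxes, and $R^{\theta-H}\le r^{\theta-H}\le M$.
Together with Step 1, this gives
\[
\cN(r)\le M^{d+H/2}\cN(Mr)+CM^{5d+10}(R/r)^{d+H}.
\]
Recall that $(5d+11)\ep_0=H/4$. Suppose that $\cN(Mr)$ is bounded by
(\ref{cover}) at scale $Mr$, with $L\ge1$. For $r$ below a threshold which does
not depend on $L$ or $B$, each term on the right is then at most half of
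(\ref{cover}). Above the threshold, the bound holds for large $L$. Induction
over dyadic $r$ completes the proof.
\end{proof}

Put $\beta=3H/4$, so that $H/2<\beta<\theta$, and write
$\|\zeta\|_\beta=\|\zeta\|+[\zeta]_\beta$. The point of the next lemma is that
the total variation of $\mu$ does not enter the bound. The proof uses a
Whitney-type regularisation and Kato's inequality.

\begin{lem}\label{pairing}
Let $\cZ\subset\RR\times\TT^d$ be a closed set with the covering property
$(\ref{cover})$, and let $\mu$ be a finite signed measure carried by $\cZ$. Let
$Y$ be bounded and continuous, zero for $t\le0$, with $\cL Y=\mu$. Let
$\|\zeta\|_\beta<\infty$ and suppose that $(Y+\zeta)\mu\le0$. Then
$\|Y\|\le\|\zeta\|$. Moreover, for small $R$, every $s$ and every $\psi$ of
class $(R,z)$,
\[
\Bigl|\int_{a>s}\psi\,d\mu\Bigr|\le CR^\theta\|\zeta\|_\beta.
\]
Here $C$ depends only on $d,H,L$ and the constant in $(\ref{class})$.
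\end{lem}

\begin{proof}
We use Kato's inequality in the following form. If $q$ is continuous and
$\cL q\le f$ on $\{q>\delta\}$, where $f\ge0$ is continuous, then
$\cL(q-\delta)^+\le f$. To see this, mollify $q$ and compose it with convex
approximations of $(\cdot-\delta)^+$ which vanish near $(-\infty,\delta]$.

On $\{Y>\|\zeta\|\}$ we have $\mu\le0$. So $(Y-\|\zeta\|)^+$ is a subsolution,
and it vanishes. The same argument for $-Y$ gives $\|Y\|\le\|\zeta\|$.

By homogeneity let $\|\zeta\|_\beta=1$. We use a partition of unity at scale
$R$, noting that $R^d\rho_{4R}$ has a bounded sum over a lattice of mesh $R$.
It is then enough to prove
\begin{align}
\Bigl|\int\omega\psi\,d\mu\Bigr|\le CR^d\label{local}
\end{align}
when $\psi$ is supported in a ball $B$ of radius $R$, $|\psi|\le1$ and
$[\psi]_\beta\le R^{-\beta}$. Here $\omega=\omega(a)$ is smooth and
nondecreasing with values in $[0,1]$; afterwards we let it tend to $1_{a>s}$.

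Let $r_j=2^{-j}R$, and let $f^{(j)}$ be the mollification of $f$ at scale
$r_j$. Choose cutoffs $\sigma_j$ which equal $1$ on $\cZ$, vanish at distance
$r_j$ from $\cZ$, and have derivatives of parabolic order $k$ bounded by
$Cr_j^{-k}$. Let $\cN_j$ be the number of balls of radius $r_j$ needed to cover
$\cZ\cap5B$. By (\ref{cover}),
\begin{align}
\cN_jr_j^{d+\beta}\le CR^d2^{jH}r_j^{H/2}\le CR^d2^{jH/2}.\label{Nj}
\end{align}
On $\cZ$ we have $\psi=\psi^{(0)}+\sum_{j\ge1}\psi_j$, where
$\psi_j=\sigma_j(\psi^{(j)}-\psi^{(j-1)})$. The first term contributes
$|\int Y\cL^*(\omega\psi^{(0)})|\le CR^d$. The function $\psi_j$ is supported
in $3B$, and
\begin{align}
\|\psi_j\|\le C2^{-j\beta},\qquad
\|\cL^*(\omega\psi_j)\|_{L^1}\le C2^{-j\beta}\cN_jr_j^d.\label{psij}
\end{align}
For the second bound we use $\int\omega'\le1$ and the fact that each time slice
of $\supp\psi_j$ has volume at most $C\cN_jr_j^d$.

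Fix $j\ge1$, and define
\[
\tilde\zeta=\zeta^{(0)}+\sum_{i=1}^j\sigma_i(\zeta^{(i)}-\zeta^{(i-1)}),
\qquad q=Y+\tilde\zeta,\qquad\delta=r_j^\beta.
\]
Then $\|q\|\le C$, and $|\tilde\zeta-\zeta|\le\delta$ on $\cZ$. By (\ref{Nj}),
\[
\int_{4B}|\cL\tilde\zeta|\le CR^d+C\sum_{i\le j}\cN_ir_i^{d+\beta}
\le CR^d2^{jH/2}.
\]
The sign condition shows that $\mu\le0$ on $\{q>\delta\}$ and $\mu\ge0$ on
$\{q<-\delta\}$. Let $q_\pm=(\pm q-\delta)^+$. By Kato's inequality,
$|\cL\tilde\zeta|-\cL q_\pm$ are nonnegative measures. Testing them against a
cutoff which equals $1$ on $3B$ and is supported in $4B$, we get
\[
|\cL q_\pm|(3B)\le CR^d2^{jH/2}.
\]
Now $q_0=q-q_++q_-$ satisfies $|q_0|\le\delta$, and
$\mu=\cL q_+-\cL q_--\cL\tilde\zeta+\cL q_0$. By (\ref{Nj}) and (\ref{psij}),
\[
\Bigl|\int\omega\psi_j\,d\mu\Bigr|\le
C2^{-j\beta}\bigl(R^d2^{jH/2}+\delta\,\cN_jr_j^d\bigr)\le CR^d2^{-jH/4}.
\]
Summing over $j$ proves (\ref{local}).
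\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$ $(3)$]
Let $(u,\eta)$ and $(\bu,\bar\eta)$ be solutions with the same initial value.
By restarting at the last time up to which they agree, it suffices to prove
that they agree on $[0,T]$ for some small $T$. The constants below do not change
when $T$ decreases. Let $\cZ$ be the union of the two contact sets, and put
\[
h=u-\bu,\qquad\nu=\int_0^1\nabla\phi(\bu+\lambda h)\,d\lambda,\qquad
\kappa=\nu\cdot v(u),\qquad e=\frac{v(u)}{\max(\kappa,1/2)}.
\]
The functions $\nu$ and $e$ are $\theta$-H\"older. For small $T$, $\|h\|$ is
small, so that $\kappa\ge1/2$ and $\nu\cdot e=1$ on $\cZ$. Let
\[
\mu=\kappa(\eta-\bar\eta),\qquad Y=G*\mu,\qquad\zeta=\nu\cdot h-Y,
\]
where the measures are restricted to $[0,T]$. Then
$v(u)(\eta-\bar\eta)=e\mu$. Since $\nu\cdot h=\phi(u)-\phi(\bu)$,
\[
(Y+\zeta)\mu=-\kappa\bigl(\phi(\bu)\eta+\phi(u)\bar\eta\bigr)\le0.
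\]
By Lemma~\ref{holder}, $\Theta=\|\zeta\|_\beta$ is finite. We extend $\zeta$
constantly in time outside $[0,T]$. Lemmas~\ref{thin} and~\ref{pairing} then
apply.

Subtract the formulae (\ref{alek}) for the two solutions. By
Proposition~\ref{flow} (2), (\ref{K}) and (\ref{pot2}),
\[
(h_t-P_{t-s}h_s)(x)=\int_{(s,t)}K^u_z\,e\,d\mu
+O\bigl((t-s)^{\theta/2}\|h\|\bigr).
\]
Consider the functions of $z'$
\[
K^u_z(z')e(z')-G(z-z')e(z),\qquad
G(z-z')\bigl((\nu\cdot e)(z)-(\nu\cdot e)(z')\bigr).
\]
By Lemma~\ref{kernel}, both are of class $(R,z)$ after multiplication by
$\chi_R$. Only $R<2\sqrt{t-s}$ contribute on $(s,t)$. By Lemma~\ref{pairing},
the $\mu$-integrals of both functions over $(s,t)$ are at most
$C(t-s)^{\theta/2}\Theta$. The bound for the first function gives
\begin{align}
\|h_t-P_{t-s}h_s-e_t\Psi_{s,t}(\mu)\|\le
C(t-s)^{\theta/2}(\|h\|+\Theta).\label{h}
\end{align}
Since $\nu\cdot e=1$ on $\cZ$, the bound for the second gives
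\[
\|(\nu_t\cdot e_t-1)\Psi_{s,t}(\mu)\|\le C(t-s)^{\theta/2}\Theta.
\]
Also $\|P_{t-s}(\nu_s\cdot h_s)-\nu_t\cdot P_{t-s}h_s\|\le
C(t-s)^{\theta/2}\|h\|$. Taking the scalar product of (\ref{h}) with $\nu_t$,
we conclude that
\[
\|\zeta_t-P_{t-s}\zeta_s\|\le C(t-s)^{\theta/2}(\|h\|+\Theta).
\]
As $\zeta_0=0$, Lemma~\ref{holder} with the exponent $\beta$ yields
\[
\Theta\le CT^{(\theta-\beta)/2}(\|h\|+\Theta).
\]
On the other hand, (\ref{h}) with $s=0$ and $\|Y\|\le\Theta$ give
$\|h\|\le C\Theta+CT^{\theta/2}\|h\|$. For small $T$ these two inequalities
force $h=0$ and $\Theta=0$. Then $Y=0$, so $\mu=0$ and $\eta=\bar\eta$.
\end{proof}

\section{Continuity of the solution mapping}

As in \cite{aida}, an a priori estimate for all solutions gives continuity at
every point of uniqueness. The approximating models below need not satisfy (S),
and their solutions need not be unique.

\begin{pro}\label{continuity}
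Suppose that Assumption~$\ref{ass}$ holds for $Z$, and let $(u,\eta)$ be the
solution on $[0,T]$. Let $Z_k\to Z$ be admissible models. Let
$u^k_0\in C^\theta(\TT^d,\bar D)$ converge uniformly to $u_0$, with
$\sup_k[u^k_0]_\theta<\infty$. Then, for large $k$, the equation with data
$(Z_k,u^k_0)$ has a solution on $[0,T]$. For any choice $(u^k,\eta^k)$ of such
solutions, $u^k\to u$ uniformly and $\eta^k\to\eta$ weakly.
\end{pro}

\begin{proof}
The constants of Theorem~\ref{main} (1) can be taken common to all $Z_k$. Let
$T_0$ correspond to the bound
\[
B_0=\sup_k[u^k_0]_\theta+\sup_{t\le T}[u_t]_\theta+C_*+1,
\]
and decrease it so that it divides $T$. On $[0,T_0]$ solutions exist. All of
them satisfy (\ref{apriori}), and they satisfy (\ref{davie}) with a common
constant by Lemma~\ref{voc}. The passage to the limit in Section 3, together
with the continuity of $S$ in the model, shows that every subsequence has a
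further subsequence converging to a solution for $(Z,u_0)$. By
Theorem~\ref{main} (3) this solution is $(u,\eta)$. Moreover, for large $k$,
\[
[u^k_{T_0}]_\theta\le C_*+[u_0]_\theta+CT_0^{-\theta/2}\|u^k_0-u_0\|\le B_0.
\]
So the argument can be repeated on $[T_0,2T_0]$ with the same $B_0$. After
finitely many steps we reach $T$.
\end{proof}

\section{Examples}

\subsection{Gaussian noises}

We consider independent noises $\xi_1,\dots,\xi_m$ of one of the following two
types, and assume $0<H\le1$.
\begin{itemize}
\item[(I)] $\xi_i=(1-\Delta)^{-\varsigma/2}W_i$, where $W_i$ is space-time
white noise, and $H=1+\varsigma-d/2$.
\item[(II)] $d\ge2$, $\xi_i=(1-\Delta)^{-\varsigma/2}W_i$, where $W_i$ is white
noise on $\TT^d$, constant in time, and $H=2+\varsigma-d/2$.
\end{itemize}
In both cases $\varsigma>-1$. The choice $\varsigma=0$ gives space-time white
noise for $d=1$ and spatial white noise for $d=2,3$.

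\begin{pro}\label{gauss}
For these noises and $\theta<H$, condition {\rm(S)} holds almost surely.
\end{pro}

We first note a fact about independent Gaussian variables.

\begin{lem}\label{minima}
Fix $\lambda,k>0$ and let $L$ be large. Let $Y_1,\dots,Y_J$, $J\le L^k$, be
independent Gaussian variables with variance one and arbitrary means. With
probability at least $1-2e^{-\sqrt L}$, at most $L$ indices $j$ satisfy
$Y_j\le\min_iY_i+\lambda$.
\end{lem}

\begin{proof}
We may assume $J>L$. Choose $c$ with $\sum_jP(Y_j\le c)=\sqrt L$. Then
$P(\min_jY_j>c)\le e^{-\sqrt L}$. Let $q=1/(4k+4)$. A shift of the mean and
H\"older's inequality give $P(Y_j\le c+\lambda)\le CP(Y_j\le c)^{1-q}$. Hence
\[
\sum_jP(Y_j\le c+\lambda)\le CJ^q\sqrt L\le CL^{3/4}.
\]
By Chernoff's bound, the probability that more than $L$ of the $Y_j$ are at
most $c+\lambda$ is at most $(eCL^{-1/4})^L\le e^{-L}$.
\end{proof}

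\begin{proof}[Proof of Proposition~$\ref{gauss}$]
Let $X_i$ be the stationary solution of $(\cL+1)X_i=\xi_i$. By Kolmogorov's
criterion it is almost surely $\theta$-H\"older, and $\cL X_i-\xi_i=-X_i$ is
bounded on $[0,T]$. We restrict $\ell$ and $p$ to nets of mesh $r^2$ and replace
the level $r^H$ by $2r^H$. For small $r$ this covers all $\ell$ and $p$. The
number of triples $(Q,\ell,p)$ is now polynomial in $1/r$. We fix one triple,
and note that $\ell\cdot X$ has the law of $X_1$.

Consider type (I). Divide the $r$-boxes in $Q$ into $3^{d+1}$ classes according
to their indices modulo $3$. Let $Q_j$ be the boxes of one class, with corners
$(t_j,x_j)$. Take $\tilde f\in C_c^\infty((-1,2)^{1+d})$ equal to $|x|^2/(2d)$
near $[0,1]^{1+d}$, and put
\[
f_j(t,x)=r^H(\Delta\tilde f)\bigl((t-t_j)/r^2,(x-x_j)/r\bigr).
\]
The $f_j$ have disjoint supports, and $f_j=r^H$ on $Q_j$. Let $W^k$ be the
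$L^2$ Sobolev space of order $k$ on $\TT^d$. For real numbers $c_j$, and for
$k=-2$ or $k\in\mathbb N$, scaling gives
\[
\Bigl\|\sum_jc_j(\cL+1)f_j\Bigr\|_{L^2(\RR,W^k)}\le
Cr^{H-1+d/2-k}\Bigl(\sum_jc_j^2\Bigr)^{1/2}.
\]
For $k=-2$ we use that $f_j$ is a Laplacian. By interpolation the same bound
holds for $k=\varsigma$, where the power of $r$ is zero. Thus $\sum_jc_jf_j$ has
Cameron--Martin norm at most $C_0(\sum_jc_j^2)^{1/2}$ for $X_1$. Equivalently,
the covariance of $X_1$ dominates $C_0^{-2}\sum_jf_j\otimes f_j$. So $X_1$ has
the law of
\[
X'+C_0^{-1}\sum_j\omega_jf_j,
\]
where the $\omega_j$ are independent standard Gaussian variables, independent
of the continuous field $X'$.

Given $X'$, the variables $Y_j=C_0r^{-H}\min_{Q_j}(X_1+p\cdot x)$ are
independent Gaussian variables with variance one. If $Q_j$ meets the set
$\{f\le\min_Qf+2r^H\}$, then $Y_j\le\min_iY_i+2C_0$. We apply
Lemma~\ref{minima} with $L=M^{H/4}$. Outside an event of probability
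$C\exp(-M^{H/8})$, the set meets at most $3^{d+1}M^{H/4}\le M^{d+H/2}$ boxes.

For type (II), $X$ does not depend on time. We use bumps in $x$ only. The power
of $r$ becomes $H-2+d/2-k$, which again vanishes at $k=\varsigma$. The set then
meets at most $3^dM^{H/4}$ spatial cubes, and hence at most
$3^dM^{2+H/4}\le M^{d+H/2}$ boxes, because $d\ge2$.

Since $M\ge r^{-\ep_0}$, a union bound and the Borel--Cantelli lemma finish the
proof.
\end{proof}

\subsection{Renormalised approximations}

Let $\xi^\delta$ be the convolution of $\xi$ with a smooth mollifier of scale
$\delta$ which is even in $x$. Let $Z^\delta$ be its BPHZ model \cite{bhz},
built with a kernel which is even in $x$. By \cite{bcch}, the flow of
$Z^\delta$ is that of the classical equation
\begin{align}
\cL u=F^\delta(z,u):=g_0(u)+\sum_{i=1}^mg_i(u)\xi^\delta_i
+\sum_{\mathfrak t}c^\delta_{\mathfrak t}\Upsilon_{\mathfrak t}(u).
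\label{renormalised}
\end{align}
The last sum is over trees of negative degree. The $c^\delta_{\mathfrak t}$ are
constants, and each $\Upsilon_{\mathfrak t}$ is a polynomial in the $g_i$ and
their derivatives. No term with $\nabla u$ occurs. Indeed, a tree of negative
degree carries at most one polynomial factor, which is spatial, and the constant
of a tree with such a factor vanishes by the symmetry $x\mapsto-x$.

\begin{pro}\label{smooth}
Let $(u,\eta)$ satisfy {\rm(i)} and {\rm(ii)} of Definition~$\ref{solution}$.
It is a solution for $Z^\delta$ if and only if, in the sense of distributions,
\begin{align}
\cL u=F^\delta(z,u)+v(u)\eta.\label{weak}
\end{align}
\end{pro}

\begin{proof}
Assume (\ref{weak}). Then $q_t=u_t-S_{s,t}u_s$ satisfies
$\cL q=Vq+v(u)\eta$ and $q_s=0$, with a bounded matrix $V$. Iterating Duhamel's
formula gives
\[
|q_t-\Psi_{s,t}(v(u)\eta)|(x)\le
C\int_{(s,t)}\bigl(e^{\|V\|(t-a)}-1\bigr)G(z-z')\,\eta(dz'),
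\]
which implies (\ref{davie}). Conversely, assume (\ref{davie}). On an interval
$[s,t]$, the mild form of (\ref{weak}) then holds with an error whose $L^1$
norm is $o(t-s)+O\bigl((t-s)^{\theta/2}\eta((s,t]\times\TT^d)\bigr)$. Summing
over a partition and letting the mesh tend to zero gives (\ref{weak}).
\end{proof}

The convergence of $Z^\delta$ in probability concerns only the equation without
reflection, and we take it from the literature. For one noise, it is proved in
\cite[Section 10.4]{hairer} for spatial white noise on $\TT^2$ and in \cite{hp}
for space-time white noise on $\TT$. For several noises and other exponents, it
holds under the hypotheses of the general theorems in \cite{ch,hs}.

\begin{cor}\label{cor}
Let $\xi$ be of type {\rm(I)} or {\rm(II)}, and let
$H/(1+\ep_0)<\theta<\alpha<H$. Suppose that $Z^\delta\to Z$ in probability, and
take $\delta_k\to0$ along which the convergence is almost sure. Outside one null
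set, the following hold for all $D,v,g$ satisfying {\rm(N)} and all
$u_0\in C^\theta(\TT^d,\bar D)$.
\begin{enumerate}
\item[$(1)$] Equation $(\ref{eq})$ has a unique maximal solution $(u,\eta)$ on
an interval $[0,T^*)$. If $T^*<\infty$, then $[u_t]_\theta\to\infty$ as
$t\uparrow T^*$. For normal reflection in a convex domain, $T^*=\infty$.
\item[$(2)$] Let $T<T^*$. For large $k$, equation $(\ref{weak})$ with
$\delta=\delta_k$ has a solution on $[0,T]$ satisfying {\rm(i)} and {\rm(ii)}.
Any sequence of such solutions converges to $(u,\eta)$, uniformly in the first
component and weakly in the second.
\end{enumerate}
\end{cor}

\begin{proof}
Combine Theorem~\ref{main} with Propositions~\ref{continuity}, \ref{gauss}
and~\ref{smooth}.
\end{proof}

\begin{exm}
Let $d=2$, let $\xi_1$ be spatial white noise and $m=1$. Let $D$ be the unit
ball of $\RR^n$ with normal reflection, and suppose that $c\cdot g_1(c)\ne0$ for
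$|c|=1$. The approximating equation is
\[
\cL u^\delta=g_0(u^\delta)+g_1(u^\delta)\xi_1^\delta
-c_\delta\,(g_1\cdot\nabla)g_1(u^\delta)-u^\delta\eta^\delta,\qquad
|u^\delta|\le1,
\]
where $c_\delta$ is the usual logarithmically divergent constant of the
parabolic Anderson model. Its solutions converge on every bounded time interval
to the unique global solution of (\ref{eq}).
\end{exm}

\section{Appendix: the flow without reflection}

We prove Proposition~\ref{flow}. We allow any number of components and any
smooth $g_i$. The constants depend only on finitely many derivatives of $g_i$ on
a bounded set. Weighted estimates for linear equations with Dirac initial data
were obtained in \cite{hl}. We localise the standard estimates instead.

Fix $\gamma\in(2-\alpha,2)$ and put $\Xi_0=\mathbf1$. We work on
$(s,s+r^2]\times\TT^d$ with the spaces of \cite[Definition 6.2]{hairer}, which
allow a singularity at time $s$. Let $\|\cdot\|_0$ be the norm of
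$\mathcal D^{\gamma,0}$ on the function-like sector, and $\|\cdot\|_*$ that of
$\mathcal D^{\gamma+\alpha-2,\alpha-2}$. Let $\cR$ be the reconstruction
operator and $\cP$ the abstract heat convolution started at time $s$. We use
three facts.
\begin{itemize}
\item[(R1)] \cite[Propositions 6.12, 6.13]{hairer} We have
$\|UV\|_0\le C\|U\|_0\|V\|_0$ and $\|U\Xi_i\|_*\le C\|U\|_0$. Composition with a
smooth function is bounded and Lipschitz on bounded sets of
$\mathcal D^{\gamma,0}$.
\item[(R2)] \cite[Theorem 7.1, Lemma 7.3]{hairer} We have
$\|\cP F\|_0\le Cr^\theta\|F\|_*$, and $\cR\cP F$ solves $\cL q=\cR F$ with zero
initial value. On an open set where $F=0$, $\cR F$ vanishes and $\cP F$ is the
Taylor jet of $\cR\cP F$.
\item[(R3)] If the derivatives of $q$ of parabolic order $k\le3$ are bounded by
$(t-s)^{-k/2}$, then the jet of $q$ has norm $\|q\|_0\le C$. This is Taylor's
formula.
\end{itemize}

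By (R3), $\|P_{\cdot-s}u\|_0\le C\|u\|$. By (R1) and (R2), for $r^2\le\tau$ the
equation
\[
U=P_{\cdot-s}u+\cP\sum_{i=0}^mg_i(U)\Xi_i
\]
is solved by contraction in a ball of $\mathcal D^{\gamma,0}$. We have
$S_{s,t}u=\cR U(t)$ and $\|U-P_{\cdot-s}u\|_0\le Cr^\theta$. The identity
\begin{align}
g_i(U)-g_i(\bar U)=\int_0^1g_i'\bigl(\bar U+\lambda(U-\bar U)\bigr)\,d\lambda\;
(U-\bar U)\label{mvt}
\end{align}
holds for modelled distributions. With (R1), it shows that composition is $C^1$,
so $S_{s,t}$ is $C^1$. The dependence on the model and the flow property are as
in \cite[Theorem 7.8, Proposition 7.11]{hairer} and \cite{hp}. This proves (1).
For constant data, $\|g_i(U)-g_i(c)\|_0\le Cr^\theta$, and a second use of (R2)
proves (4).

Let $R_{s,t}u=S_{s,t}u-P_{t-s}u$. The main step is the following.

\begin{lem}\label{weighted}
For $\|u\|,\|\bu\|\le b+1$ and $t-s=r^2$ small,
\[
|R_{s,t}u-R_{s,t}\bu|(x)\le Cr^\theta\sup_ye^{-|x-y|/r}|u-\bu|(y).
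\]
\end{lem}

\begin{proof}
Let $\{\sigma_j\}$ be a smooth partition of unity on $\TT^d$ at scale $r$. Thus
the centres $y_j$ form a lattice of mesh comparable to $r$, $\sigma_j$ is
supported within distance $cr$ of $y_j$, and
$|\nabla^k\sigma_j|\le C_kr^{-k}$. By (R3), $\|\sigma_j\|_0\le C$. We claim that
if $F$ vanishes outside $\supp\sigma_j$, then
\begin{align}
\|\sigma_i\cP F\|_0\le Cr^\theta e^{-2|y_i-y_j|/r}\|F\|_*.\label{offdiagonal}
\end{align}
For $|y_i-y_j|\le5cr$ this follows from (R1) and (R2). Otherwise let
$q=\cR\cP F$, so that $\|q\|\le Cr^\theta\|F\|_*$. Take a cutoff $\sigma$ at
scale $r$ which equals $1$ within distance $2cr$ of $y_j$ and vanishes beyond
$3cr$. Then
\[
\cL\bigl((1-\sigma)q\bigr)=2\operatorname{div}(q\nabla\sigma)-q\Delta\sigma,
\]
with zero initial value. By Duhamel's formula and the Gaussian bounds, the
derivatives of $q$ of order $k\le3$ on $\supp\sigma_i$ are at most
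$Cr^{-k}e^{-2|y_i-y_j|/r}\|q\|$. There $\cP F$ is the jet of $q$, so (R3) gives
(\ref{offdiagonal}).

Let $h=u-\bu$ and $V=U-\bar U$. By (\ref{mvt}),
$V=P_{\cdot-s}h+\cP\sum_k\Lambda_kV\Xi_k$ with $\|\Lambda_k\|_0\le C$. Put
\[
a_j=\|\sigma_jP_{\cdot-s}h\|_0,\qquad
e_j=\|\sigma_j(V-P_{\cdot-s}h)\|_0.
\]
Writing $V=\sum_j\sigma_jV$ and using (\ref{offdiagonal}), we obtain
\[
e_i\le Cr^\theta\sum_je^{-2|y_i-y_j|/r}(a_j+e_j).
\]
With $w_j=e^{-|x-y_j|/r}$ this gives
$\max_jw_je_j\le Cr^\theta\max_jw_j(a_j+e_j)$. For small $r$ the $e_j$ on the
right can be absorbed. By the Gaussian bounds and (R3),
$w_ja_j\le C\sup_ye^{-|x-y|/r}|h(y)|$. Finally, the left side in the lemma is at
most the sum of the boundedly many $e_j$ with $\sigma_j(x)\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{flow}$ $(2)$ and $(3)$]
Fix an integer $J$. Let $r_j=2^{j-J}r$ and $s_j=s+r_j^2$ for $0\le j\le J$, and
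put $s_{-1}=s$, $r_{-1}=r_0$. First suppose that
$|u-\bu|\le\delta\rho_{r_0}(\cdot-y)$ for some $\delta>0$ and some $y$. Let
$h_j=S_{s,s_j}u-S_{s,s_j}\bu$. Let $A_j$ be the least constant such that
$|h_j|\le A_j\delta\rho_{r_j}(\cdot-y)$, so that $A_{-1}\le1$. By
Lemma~\ref{weighted}, $E_j=h_j-P_{s_j-s_{j-1}}h_{j-1}$ satisfies
\[
|E_j|\le Cr_j^\theta A_{j-1}\delta\rho_{r_j}(\cdot-y).
\]
We have
\[
h_k=P_{r_k^2}(u-\bu)+\sum_{j=0}^kP_{r_k^2-r_j^2}E_j.
\]
By (\ref{rho}), $P_{r_k^2-r_j^2}\rho_{r_j}\le C\rho_{r_k}$ for $j\le k$, and
$P_{r_k^2}\rho_{r_0}\le C\rho_{r_k}$. Hence
$A_k\le C+C\sum_{j\le k}r_j^\theta A_{j-1}$. Since
$\sum_jr_j^\theta\le Cr^\theta$, the discrete Gronwall lemma gives $A_k\le C$,
uniformly in $J$. Taking $k=J$, we get
\begin{align}
|R_{s,t}u-R_{s,t}\bu|\le Cr^\theta\delta\rho_r(\cdot-y).\label{bump}
\end{align}

For general $u$ and $\bu$, take a partition of unity $\{\sigma_j\}$ at scale
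$r_0$. We pass from $\bu$ to $u$ by adding the functions $\sigma_j(u-\bu)$ one
at a time. All intermediate functions have norm at most $b$. Estimate
(\ref{bump}) applies to the $j$-th step with $y=y_j$ and
$\delta=Cr_0^d\sup_{\supp\sigma_j}|u-\bu|$. Summing over $j$ gives a Riemann
sum, and letting $J\to\infty$ proves (2).

For (3), let $\delta=\|u-\bu\|>0$. Consider the system with twice as many
components and the coefficients
\[
(c,c')\longmapsto\Bigl(g_i(c),\ \int_0^1g_i'(c+\lambda\delta c')\,d\lambda\;c'
\Bigr).
\]
Their derivatives are bounded on bounded sets, uniformly in $\delta\le2b$. By
(\ref{mvt}), the flow of this system is
\[
(u,w)\longmapsto
\bigl(S_{s,t}u,\ \delta^{-1}(S_{s,t}(u+\delta w)-S_{s,t}u)\bigr).
\]
Apply (2) to this system with the data $(u+h,w)$ and $(u,w)$, where
$w=(\bu-u)/\delta$. The second component of the resulting inequality is (3).
\end{proof}

\begin{thebibliography}{99}

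\bibitem{aida}
S.~Aida, Rough differential equations containing path-dependent bounded
variation terms, J. Theoret. Probab. (2024), arXiv:1608.03083.

\bibitem{alekseev}
V.M.~Alekseev, An estimate for the perturbations of the solutions of ordinary
differential equations, Vestnik Moskov. Univ. Ser. I Mat. Meh. (1961), no.~2,
28--36.

\bibitem{bounebache}
S.K.~Bounebache, A random string with reflection in a convex domain, Stoch.
Anal. Appl. 29 (2011), 523--549.

\bibitem{bcch}
Y.~Bruned, A.~Chandra, I.~Chevyrev and M.~Hairer, Renormalising SPDEs in
regularity structures, J. Eur. Math. Soc. 23 (2021), 869--947.

\bibitem{bhz}
Y.~Bruned, M.~Hairer and L.~Zambotti, Algebraic renormalisation of regularity
structures, Invent. Math. 215 (2019), 1039--1156.

\bibitem{bl}
K.~Burdzy and J.M.~Lee, Multiplicative functional for reflected Brownian motion
via deterministic ODE, arXiv:0805.3740.

\bibitem{ch}
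A.~Chandra and M.~Hairer, An analytic BPHZ theorem for regularity structures,
arXiv:1612.08138.

\bibitem{dmz}
R.C.~Dalang, C.~Mueller and L.~Zambotti, Hitting properties of parabolic
s.p.d.e.'s with reflection, Ann. Probab. 34 (2006), 1423--1450.

\bibitem{davie}
A.M.~Davie, Differential equations driven by rough paths: an approach via
discrete approximation, Appl. Math. Res. Express (2007), Art. ID abm009.

\bibitem{dght}
A.~Deya, M.~Gubinelli, M.~Hofmanov\'a and S.~Tindel, One-dimensional reflected
rough differential equations, Stochastic Process. Appl. 129 (2019), 3261--3281.

\bibitem{dmp}
C.~Donati-Martin and \'E.~Pardoux, White noise driven SPDEs with reflection,
Probab. Theory Related Fields 95 (1993), 1--24.

\bibitem{gassiat}
P.~Gassiat, Non-uniqueness for reflected rough differential equations, Ann.
Inst. Henri Poincar\'e Probab. Stat. 57 (2021), 1369--1387.

\bibitem{hairer}
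M.~Hairer, A theory of regularity structures, Invent. Math. 198 (2014),
269--504.

\bibitem{hl}
M.~Hairer and C.~Labb\'e, Multiplicative stochastic heat equations on the whole
space, J. Eur. Math. Soc. 20 (2018), 1005--1054.

\bibitem{hp}
M.~Hairer and \'E.~Pardoux, A Wong--Zakai theorem for stochastic PDEs, J. Math.
Soc. Japan 67 (2015), 1551--1604.

\bibitem{hs}
M.~Hairer and R.~Steele, The BPHZ theorem for regularity structures via the
spectral gap inequality, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{lzz}
H.~Li, H.~Zhang and K.~Zhang, Reflected backward stochastic differential
equations with rough drivers, arXiv:2407.17898.

\bibitem{np}
D.~Nualart and \'E.~Pardoux, White noise driven quasilinear SPDEs with
reflection, Probab. Theory Related Fields 93 (1992), 77--89.

\bibitem{tanaka}
H.~Tanaka, Stochastic differential equations with reflecting boundary condition
in convex regions, Hiroshima Math. J. 9 (1979), 163--177.

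\bibitem{zambotti}
L.~Zambotti, Random Obstacle Problems, Lecture Notes in Mathematics 2181,
Springer, 2017.

\bibitem{zhang}
T.~Zhang, Systems of stochastic partial differential equations with reflection:
existence and uniqueness, Stochastic Process. Appl. 121 (2011), 1356--1372.

\end{thebibliography}
\end{document}
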